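\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newcommand{\HH}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathsf P}
\newcommand{\e}{\epsilon}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\title{Dobrushin states in the discrete Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{82B20, 82B24, 60K35}
\keywords{Ising model, Gibbs states, Heisenberg group, rigid interfaces}

\begin{document}
\begin{abstract}
We prove that the low temperature Ising model on the standard Cayley graph of the discrete Heisenberg group has Gibbs states that are not translation invariant, and that it has infinitely many extremal states. The flat ground states violate the Peierls condition. The interface is held in place by entropy: it settles on a single layer, which remains disordered.
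\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

On an amenable transitive graph, every invariant Gibbs state of the Ising model is a mixture of the plus and minus states \cite{Ra}. Whether there are other Gibbs states depends on the geometry of the graph. On $\Z^2$ there are none \cite{Ai,Hi}. On $\Z^d$, $d\ge3$, Dobrushin constructed low temperature states with a rigid interface \cite{Do}; see also \cite{vB}. For $d\ge4$, such states were recently obtained at all subcritical temperatures \cite{JL}. Interface states also exist on hyperbolic lattices \cite{SS,DCL,Ve}. To our knowledge, the question has remained open for the Heisenberg group, the simplest group of polynomial growth that is not virtually abelian.

We first fix the model. The \emph{discrete Heisenberg group} $\HH$ is $\Z^3$ with the product
\[
(k,y,z)(k',y',z')=(k+k',\,y+y',\,z+z'+ky').
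\]
The standard generators $a=(1,0,0)$ and $b=(0,1,0)$ give the edges
\[
(k,y,z)\sim(k+1,y,z),\qquad (k,y,z)\sim(k,y+1,z+k),
\]
called $a$-edges and $b$-edges. The Ising model at inverse temperature $\beta$ gives the weight $e^{-2\beta}$ to each \emph{broken} edge, that is, to each edge whose two spins differ.

The natural candidate for a rigid interface separates the layers $k\le0$ from the layers $k>0$. There are three obstacles to the Euclidean arguments. First, the $b$-edges split each layer into disjoint lines. Flipping a segment of a line next to the interface costs only two broken edges, whatever its length, so the Peierls condition fails. Second, the symmetry $(k,y,z)\mapsto(-k,y,-z)$ does not fix a layer pointwise, so the reflection argument of \cite{vB} does not apply. Third, the translation between consecutive layers is a shear, which moves points by unbounded distances. Hence one cannot erase a contour by shifting its interior, as in \cite{Do}.

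Nevertheless, rigid interfaces exist.

\begin{theorem}\label{main}
For every sufficiently large $\beta$ there is a Gibbs state $\mu$ of the Ising model on $\HH$ such that, with $n=\lceil\beta^2\rceil$:
\begin{enumerate}
\item $\mu\big(\sigma_{(k,y,z)}=-\operatorname{sgn}k\big)\ge1-e^{-2\beta}$ for all $k\ne0$ and all $y,z$;
\item $\mu\big(\,\big|\sum_{z=jn}^{jn+n-1}\sigma_{(0,y,z)}\big|\le n/4\big)\ge1-e^{-2\beta}$ for all $y,j$.
\end{enumerate}
In particular, $\mu$ is not a mixture of the plus and minus states, and there are infinitely many extremal Gibbs states.
\end{theorem}

The mechanism is as follows. A layer that has plus spins below it and minus spins above it consists of free one-dimensional Ising chains, and gains their free energy. Lines in consecutive layers have different slopes, so they cross, and a plus line passing over a minus line is expensive. Therefore two consecutive layers cannot be disordered at the same place. To pass from one disordered layer to the next, many lines must be frozen, and this costs entropy.

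In the continuous Heisenberg group, the non-crossing of horizontal lines on an intrinsic graph is a known source of rigidity; see \cite{BSV} and \cite[Section 3]{Go}. The entropic effect is close to the ordering of long rods \cite{IVZ,DG}. We follow the scheme of Pirogov--Sinai theory \cite{Za}, which was extended to disordered phases in \cite{BKL} and to interfaces in \cite{HKZ}. We also use a positivity device from \cite{DKS}, and we group defects by scales as in \cite{FS}. The main new points are the contour estimate of Section~\ref{sec:weight} and a decomposition that is compatible with the shear. We treat only the standard generators and low temperatures.

Section~\ref{sec:prel} introduces the scales and the reference measure. Section~\ref{sec:int} defines the interface and its defects. In Section~\ref{sec:fam} we group the defects into families, and in Section~\ref{sec:weight} we estimate their weights. Theorem~\ref{main} is proved in Section~\ref{sec:end}. The Appendix collects some auxiliary inequalities.

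\section{Preliminaries}\label{sec:prel}

\subsection{Geometry}
A \emph{layer}, a \emph{slice} and a \emph{column} are obtained by fixing $k$, $y$ and $(y,z)$, respectively. The \emph{line} $(k,\zeta)$ is $\{(k,y,\zeta+ky):y\in\Z\}$. The lines $(k,\zeta)$ and $(k+1,\zeta')$ \emph{cross}: they pass through a common column in the slice $y=\zeta-\zeta'$.

We use the left-invariant distance
\[
d(p,p')=\max\Big\{|k-k'|,\ |y-y'|,\ \big|z-z'-\tfrac{k+k'}2(y-y')\big|^{1/2}\Big\}.
\]
Edges have length one. For $t\ge1$, the ball $B(p,t)$ has at most $Ct^4$ vertices, and it meets each layer in a parallelogram or not at all. Distances between edges, or other objects, are distances between their vertex sets.

A broken $b$-edge is a \emph{kink}. A broken $a$-edge is a \emph{face} if its lower spin is $+$, and an \emph{inversion} otherwise.

\subsection{Blocks}
In Section~\ref{sec:int} we fix a number $\e=(1+o(1))e^{-2\beta}$. Let $w$ be the largest multiple of $n$ with $w\le1/(1000\e)$, and set
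\[
L=nw,\qquad R=100n.
\]
The letters $c,C$ denote positive absolute constants, and $\PP$ denotes a power of $\beta$ with an absolute exponent. All three may change from line to line. We always take $\beta$ large. Note that $e^{-cn}$ is smaller than every fixed power of $\e$.

A \emph{band} is the union of the $n$ lines $(k,\zeta)$ with $jn\le\zeta<(j+1)n$. Its intersection with a slice is a \emph{section}. The $b$-edges of a band between the slices $y$ and $y+1$ form its \emph{step} $y$. A \emph{window} is an interval $[iw,(i+1)w)$ of steps.

The \emph{block} $(k,i,j)$ consists of the vertices and steps of the band with $iL\le y<(i+1)L$. Its \emph{trajectory} is the list of the spins in the sections $iL\le y\le(i+1)L$. Its four \emph{neighbours} are obtained by changing $i$ or $j$ by one. The left translations by $a$, $(0,L,0)$ and $(0,0,n)$ generate a group that permutes the blocks transitively. All the bulk notions below are invariant under this group.

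For a section $s$, let $\Sigma(s)$ be the sum of its spins, and let $\rho(s)=|\Sigma(s)|/n$. A \emph{burst} is a pair consisting of a band and a window in which the band has at least $n/100$ kinks. A block is \emph{good} if it has no burst and all sections of its trajectory have $\rho\le1/4$. We will often use the following consequence:
\begin{equation}\label{steady}
\parbox{0.82\textwidth}{along at most $w$ consecutive steps lying in good blocks, a band has lines of both signs that have no kink.}
\end{equation}
Any two sections with $\rho\le1/4$ are the ends of a good trajectory: flip one line in each window, in a suitable order.

\subsection{The reference measure}
Choose the sections with $y\in L\Z$ independently and uniformly. Given them, choose the trajectories of the blocks independently, with probabilities proportional to $\e^{\#\text{kinks}}$. We write $\E$ for the resulting expectation. Sets of blocks that contain no equal or neighbouring pair of blocks, one from each set, are independent.

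For a block $B$ with end sections $s,s'$, put
\[
\chi_B=1_{\{B\text{ good}\}}\prod_{i=1}^n(1+\theta s_is_i'),\qquad
\theta=\Big(\frac{1-\e}{1+\e}\Big)^L\le e^{-cn}.
\]
The total weight of one line of $B$ with given ends is $\frac12(1+\e)^L(1+\theta s_is_i')$. Hence, for $m$ consecutive blocks of a band and a function $h$ of their trajectories,
\begin{equation}\label{ref}
\sum_{\text{good trajectories}}\e^{\#\text{kinks}}\,h=2^n(1+\e)^{mnL}\,\E\Big[h\prod_B\chi_B\Big].
\end{equation}
Chernoff's bound for the number of kinks in a window, and Hoeffding's bound for each section, give
\begin{equation}\label{chi}
0\le\chi_B\le1+e^{-cn},\qquad \E(\chi_B-1)^2\le e^{-cn}.
\end{equation}
The same holds if one end section is fixed and has $|\Sigma|\le1$.

\section{The interface and its defects}\label{sec:int}

\subsection{Decorated interfaces}
Let $\eta$ be $+$ on the layers $k<0$, $-$ on the layers $k>0$, and $(-1)^z$ on layer $0$. Let $\Lambda$ be a rectangle of columns made of blocks of layer $0$, and let $\Lambda'$ be obtained by adding $R^3$ blocks on each side.

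Consider the Ising measure with boundary condition $\eta$ and the following free spins: those in $[-H,H]\times\Lambda$, and those of layer $0$ over $\Lambda'$, apart from the sections on the boundary of $\Lambda'$. Condition it on all blocks of layer $0$ outside $\Lambda$ being good. Let $\mu_\Lambda$ be a limit point as $H\to\infty$. Every limit point of $\mu_\Lambda$ as $\Lambda\uparrow\Z^2$ is a Gibbs state.

Call two edges \emph{close} if their distance is at most $5$. The relators $[a,[a,b]]$ and $[b,[a,b]]$ have length at most $10$. So each component of the set of broken edges, for the relation of closeness, meets every cycle in an even number of edges and is a cut; compare \cite{Ti}. Exactly one component $I$ is infinite. It is the \emph{interface}, and it is the set of broken edges of a spin configuration $\sigma_I$. The other components are \emph{bubbles}. Each has at least four edges and bounds a finite set, and they do not affect the conditioning.

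Let $|I|$ count the edges of $I$ with a free endpoint. By the cluster expansion for the bubbles (see the Appendix), the probability of $I$ is proportional to
\[
e^{-2\beta|I|}\exp\Big(-\sum_{K\text{ close to }I}\Phi_\Lambda(K)\Big),\qquad |\Phi_\Lambda(K)|\le t^{|K|},\quad t=Ce^{-2\beta}.
\]
Here $K$ ranges over finite sets of at least four edges that are connected for closeness. The sum over $I$ converges uniformly in $H$, so we may take $H=\infty$.

As in \cite{DKS}, we make the corrections positive. Let $m(K,I)$ be the number of edges counted by $|I|$ that are close to $K$. It is positive whenever $K$ is close to $I$ and $\Phi_\Lambda(K)\neq0$. Put
\[
f(K,I)=e^{t^{|K|}m(K,I)-\Phi_\Lambda(K)}-1,\qquad \tau=\sum_{K\text{ close to }e}t^{|K|},\qquad \e=e^{-2\beta-\tau}.
\]
The number $\tau=o(1)$ does not depend on the edge $e$, since the automorphism that exchanges $a$ and $b$ preserves $d$. We have $0\le f(K,I)\le(C\e)^{|K|}$.

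A \emph{configuration} $\omega$ is an interface together with a finite collection of sets $K$ close to it, called \emph{decorations}. Its spins are those of $\sigma_I$. In every column,
\begin{equation}\label{column}
\#\text{faces}-\#\text{inversions}=1 .
\end{equation}
Expanding $\prod(1+f)$, we find that the law of $I$ is the marginal of the positive weight
\begin{equation}\label{weight}
\e^{\#\text{kinks}+2\#\text{inversions}}\prod_{\text{decorations }K}f(K,I).
\end{equation}
The factor $f(K,I)$ depends only on the part of $I$ close to $K$. When all columns near $K$ lie in $\Lambda$, it is given by a left-invariant function that does not depend on $\Lambda$. We call this the \emph{bulk} weight.

A configuration is \emph{$k$-flat} on a set if that set meets no decoration, and its spins are $+$ below layer $k$ and $-$ above it. Outside a bounded set, all our configurations are $k$-flat for some $k$, with good blocks in layer $k$.

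\subsection{Defects}
A block is \emph{calm} if all blocks of its layer within distance $20R$ are good. We divide the blocks into three kinds.
\begin{itemize}
\item A \emph{sea} block is a calm block with four calm neighbours.
\item A \emph{coast} block is any other block within distance $20R$ of a good block of its layer.
\item The remaining blocks are \emph{land} blocks.
\end{itemize}
Sea and land blocks are never neighbours. A \emph{rim} block is a block that is not good but has a good neighbour. Every coast block has a rim block in its layer whose indices $i,j$ differ from its own by at most $2$ and $R^2$, respectively.

A section of layer $k$ is \emph{sandwiched} if the sections of layer $k-1$ that share a column with it are constant $+$, and those of layer $k+1$ are constant $-$. A \emph{frozen spot} consists of $5n$ consecutive columns of a slice on which one layer is $+$ and the next layer above it is $-$.

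A kink in the step from $s$ to $s'$ is \emph{free} in either of two cases:
\begin{itemize}
\item $s$ is sandwiched;
\item it is the only kink of the step, $s$ or $s'$ is constant, and the slice of $s$ contains, within $20n$ columns of $s$, a frozen spot that involves the layer of $s$.
\end{itemize}

The following edges are \emph{marks}: inversions; edges of decorations; non-free kinks outside calm blocks; and all kinks outside calm blocks within distance $R$ of such a non-free kink.

A \emph{front} is an $a$-edge whose lower endpoint lies in a section with $\Sigma>0$ and whose upper endpoint lies in a section with $\Sigma\le0$. It is \emph{stray} if neither endpoint lies in a good block.

The \emph{defects} of $\omega$ are the vertices of marks, of stray fronts and of coast blocks.

\begin{lemma}\label{pair}
Within distance $R$ of a non-free kink outside the calm blocks there is an inversion or another kink outside the calm blocks.
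\end{lemma}

\begin{lemma}\label{flat}
If $p$ lies in a calm block of layer $k$ and there is no mark within distance $20R$ of $p$, then $\omega$ is $k$-flat on $B(p,5R)$.
\end{lemma}

\begin{lemma}\label{near}
If an edge of $I$ has no defect within distance $30R$, then it lies within distance $3R$ of a vertex of a sea block, and Lemma~\ref{flat} applies at that vertex.
\end{lemma}

\subsection{Proof of Lemma \ref{pair}}
Suppose there is no such edge. After a left translation, the kink joins $(0,0,0)$ and $(0,1,0)$. Let $\ell$ be its line. Consider, for $|y|\le70n$, the bands of the layers $-1,0,1$ that meet the slice $y=0$ in $|z|\le30n$. Call a line \emph{steady} if it has no kink in this range.

A band that meets a calm block in this range has steady lines of both signs, by \eqref{steady}. In any other band, all lines except $\ell$ are steady. A steady plus line cannot lie in the layer just above a steady minus line, because their crossing would be an inversion.

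If layer $0$ has steady lines of both signs with $|z|\le20n$, then the bands of layer $1$ are constant $-$ and those of layer $-1$ are constant $+$. The section of the kink is then sandwiched.

Otherwise, by symmetry, all these steady lines are $+$. The kink is then the only one in its step, and one of the two sections of that step is constant. The line $\ell$ is $-$ for $y\ge1$ or for $y\le0$. The steady lines of layer $1$ that cross this half of $\ell$ are $-$. Thus, in the slice $y=0$, layer $1$ is $-$ on at least $18n$ consecutive columns on one side of $\ell$, which gives a frozen spot. In both cases the kink is free, a contradiction. \qed

\subsection{Proof of Lemma \ref{flat}}
Layer $k+1$ has no kink in $B(p,12R)$. Indeed, such a kink cannot lie in a calm block, since \eqref{steady} would give an inversion with layer $k$. Its section is not sandwiched, since the sections below it are not constant. A nearby frozen spot involving layer $k+1$ would give either a constant section in layer $k$, or an inversion. So the kink would be a mark.

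A plus vertex of layer $k+1$ in $B(p,10R)$ would therefore stay $+$ along its line for $2n$ steps. That line crosses a whole band of layer $k$, which gives an inversion by \eqref{steady}. Hence layer $k+1$ is $-$ in $B(p,10R)$. Likewise, layer $k-1$ is $+$ there. The claim follows by moving along columns, since there are no inversions. \qed

\subsection{Proof of Lemma \ref{near}}
We first find a front within distance $2R$ of the edge. Suppose there is a kink within distance $R$. It is free or lies in a calm block. A sandwiched section, a frozen spot and the conclusion of Lemma~\ref{flat} each provide a front.

Otherwise the edge is a face between some layers $k$ and $k+1$, and the nearby lines have no kinks. The plus line through its lower endpoint forces layer $k-1$ to be $+$ nearby. The minus line through its upper endpoint forces layer $k+2$ to be $-$ nearby. So its column contains a front between these layers.

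This front is not stray, so it has an endpoint in a good block. That block is not a coast block, and hence it is a sea block. \qed

\section{Families of defects}\label{sec:fam}

Fix $A=10^5$. For a finite set $Y$ of vertices, let $r(Y)=\operatorname{diam}Y+R$ be its \emph{radius}. Two sets \emph{clash} if
\[
d(Y,Y')\le A\min\{r(Y),r(Y')\}.
\]
Start from the single defects of $\omega$ and merge clashing sets as long as possible. Clashing persists when the sets grow, so the final partition does not depend on the order. Its classes are the \emph{families} of $\omega$. A family $Y$ is \emph{isolated} if there is no other defect within distance $Ar(Y)$. A family of smallest radius is always isolated.

\begin{lemma}\label{shell}
Let $Y$ be an isolated family, $r=r(Y)$ and $p\in Y$. There is a layer $k$ that meets $B(p,40r)$ such that $\omega$ is $k$-flat on the shell $\{100r\le d(p,\cdot)\le200r\}$, and the blocks of layer $k$ that meet this shell are sea blocks.
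\end{lemma}

We call $k$ the \emph{base layer} of $Y$. Its vertices within distance $50r$ of $Y$ are the \emph{anchors} of $Y$.

Keep $\omega$ inside $B(p,200r)$ and continue it outside as a $k$-flat configuration with good blocks. This gives a configuration $\omega_Y$ whose only family is $Y$. Conversely, we \emph{erase} $Y$ by making $\omega$ $k$-flat in this ball and replacing the trajectories of the non-sea blocks of layer $k$ there by good ones. Both operations keep the interface connected, since it crosses the shell as a single flat sheet.

Erasing $Y$ does not change the other defects. Indeed, marks and fronts are determined by the spins within distance $2R$ and by which blocks are good or calm, and a block whose status changes belongs to the coast of $Y$ or is enclosed by it.

The \emph{type} of $Y$, also denoted by $Y$, consists of its defects, its marks with their kinds, its base layer $k$, and the set of good blocks of $\omega_Y$. In $\omega_Y$, define:
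\begin{itemize}
\item $V_j(Y)$, for $j\neq k$, the set of sea blocks of layer $j$;
\item $D(Y)$, the set of land blocks of layer $k$;
\item $F(Y)\supset D(Y)$, the set of non-sea blocks of layer $k$.
\end{itemize}
These sets are contained in, or enclosed by, the coast of $Y$. Hence they lie within distance $2r(Y)$ of $Y$.

\begin{lemma}\label{sep}
Let $X,Y,Y'$ be types with $d(X,Y)>Ar$ and $d(X,Y')>Ar'$, where $r=r(Y)\le r'=r(Y')$. Suppose that anchors of $Y$ and $Y'$ lie either in a sea block and a land block of the same layer of $\omega_X$, or in sea blocks of different layers of $\omega_X$. Then
\[
d(Y,Y')>A\max\{r,r'/10\}.
\]
\end{lemma}

We now attach weights to types. Let $m(Y)$ be the number of sea blocks of $\omega_Y$ that are followed in their band by a non-sea block. Given good trajectories in the sea blocks, put
\begin{equation}\label{U}
U_Y=2^{nm(Y)}(1+\e)^{nL(\sum_j|V_j(Y)|-|F(Y)|)}\sum\e^{\#\text{kinks}+2\#\text{inversions}}\prod f .
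\end{equation}
The sum is over the remaining spins and the decorations that produce the type $Y$, and only kinks outside the sea blocks are counted.

The \emph{collar} of $Y$ is the set of blocks of its base layer that are coast blocks, neighbours of coast blocks, or within distance $30R$ of a mark. By Lemma~\ref{flat}, the collar is not empty, and $U_Y$ depends on the base layer only through the sea blocks of the collar.

Let $V$ be one of the sets $V_j(X)$ or $D(X)$. A type $Y$ \emph{lies in} $V$ if $r(Y)<r(X)$, it does not clash with $X$, and its anchors lie in $V$. A set of types with a common base layer is \emph{outer} if no two of them clash and none lies in the set $D(\cdot)$ of another. By induction on the radius, define
\begin{equation}\label{Z}
\begin{gathered}
\mathcal Z_V=\sum_{\mathcal Y}\ \prod_{Y\in\mathcal Y}W_Y\prod_{B\in V\setminus\bigcup F(Y)}\chi_B,\qquad Z(V)=\E\mathcal Z_V,\\
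W_Y=\E\Big[U_Y\prod_j\mathcal Z_{V_j(Y)}\ \Big|\ \text{base layer of }Y\Big],\qquad w_Y=\frac{W_Y}{Z(D(Y))},
\end{gathered}
\end{equation}
where $\mathcal Y$ ranges over the outer sets of types lying in $V$, with bulk weights.

We define $Z(\Lambda')$ in the same way, using all types with base layer $0$. In this case the boundary sections and the blocks outside $\Lambda'$ are fixed by $\eta$, and $U_Y$ includes the restrictions and the weights $f$ of $\mu_\Lambda$.

\begin{proposition}\label{rep}
Up to a constant factor, $Z(\Lambda')$ is the partition function of \eqref{weight}, and the term indexed by $\mathcal Y$ is the weight of the configurations whose outermost families have the types $\mathcal Y$. Moreover, for $V=\Lambda'$, $V_j(X)$ or $D(X)$,
\begin{equation}\label{gas}
Z(V)=\E\sum_{\mathcal Y}\ \prod_{Y\in\mathcal Y}w_Y\prod_{B}\chi_B .
\end{equation}
Here $\mathcal Y$ ranges over all sets of pairwise non-clashing types in $V$, and $B$ over the blocks of $V$ outside their coasts. The outermost types in \eqref{gas} have the same weights as the outer sets in \eqref{Z}.
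\end{proposition}

\subsection{Proof of Lemma \ref{shell}}
Take $p$ as the origin. The interface passes within distance $25r$ of $Y$, and it is connected and unbounded. So it has an edge at distance between $35r$ and $36r$ from $p$. Lemma~\ref{near} gives a vertex of a sea block in $B(p,40r)$, say in layer $k$. The part of layer $k$ in $\{2r\le d\le Ar/2\}$ is connected and meets no coast block. Hence it lies in sea blocks.

Any edge of $I$ in $\{32r\le d\le300r\}$ is near a sea block of some layer $k'$, and the same argument applies to $k'$. Then the column $(\lceil1000r\rceil,0)$ meets sea blocks in both layers. If $k\ne k'$, Lemma~\ref{flat} gives either a contradiction or an inversion between the two layers in this column. So $k'=k$, and every edge of $I$ in this region has an endpoint in layer $k$.

Finally, take a vertex of the shell outside layer $k$. Follow its line, increasing $|y|$ up to $\lceil200r\rceil$, and then follow its column to the layer $k\pm1$ on the same side. This path stays in $\{32r\le d\le300r\}$ and has no broken edge. Its last vertex has the required sign, by Lemma~\ref{flat}. \qed

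\subsection{Proof of Lemma \ref{sep}}
Suppose the conclusion fails. The two anchors $q,q'$ are then at distance at most $t=A\max\{r,r'/10\}+102r'$. The balls $B(q,0.85t)$ and $B(q',0.85t)$ contain no defect of $X$. If $r'\le10r$, this follows from $0.85t\le(A-50)r$. If $r'>10r$, it follows from $2t\le(A-50)r'$.

Translate so that $q=0$, and write $q'=(k',y',\tilde z+k'y'/2)$. Then $|k'|,|y'|\le t$ and $|\tilde z|\le t^2$. Consider the column nearest to $(y'/2,\ \tilde z/2+k'y'/8)$. Its vertices between the layers $0$ and $k'/2$ are within distance $0.8t$ of $q$. Those between the layers $k'/2$ and $k'$ are within distance $0.8t$ of $q'$.

The two balls meet the layers of their centres in parallelograms without coast. So the column meets layer $0$ in a block of the same kind as that of $q$, and it meets layer $k'$ in a block of the same kind as that of $q'$. If $k'=0$, this is a contradiction. If $k'\neq0$, both blocks are sea blocks, and Lemma~\ref{flat} gives a contradiction or an inversion in the column, as before. \qed

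\subsection{Proof of Proposition \ref{rep}}
Erase the families in order of increasing radius. Read backwards, this builds each configuration by inserting types in order of decreasing radius. A type can be inserted exactly when it clashes with no earlier type and its anchors lie in sea blocks. Indeed, its ball is then flat, by the argument of Lemma~\ref{shell}.

At each stage, the sea blocks are what remains of layer $0$ and of the sets $V_j(X)$, after removing the sets $F(Y)$ of the types already inserted there. Thus each type is either outermost or a \emph{child} of a unique $X$, and the types inserted in a given $V_j(X)$ form an outer set.

We check that the only clashes to be excluded are those already excluded in \eqref{Z}. If $Y_1$ lies in $V_j(Y)$ or $D(Y)$, then
\[
Ar(Y_1)<d(Y_1,Y)\le2r(Y)+50r(Y_1).
\]
By iteration, every descendant $Y_2$ of $Y$, together with its $Ar(Y_2)$-neighbourhood, lies within distance $7r(Y)$ of $Y$. So it does not clash with any set at distance more than $Ar(Y)/10$ from $Y$, and it does not clash with the descendants of another type $Y'$ if $d(Y,Y')>A\max\{r(Y),r(Y')\}/10$. This handles ancestors and larger siblings. Lemma~\ref{sep} handles children of $X$ in different layers, and a child of $X$ paired with a smaller sibling of $X$. It also handles a type lying in $D(X)$ paired with a smaller sibling of $X$.

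Inserting $Y$ increases the number of maximal runs of sea blocks by $m(Y)$, and the number of sea blocks by $\sum_j|V_j(Y)|-|F(Y)|$. So \eqref{ref} turns \eqref{weight} into \eqref{Z}.

All types lying in $V_j(X)$ or $D(X)$ have bulk weights. Indeed, every section of $V_j(X)$ or $D(X)$ is surrounded by columns that differ from the boundary condition, or by the coast enclosing a non-good region of $\Lambda$. The columns used by such a type are well inside the region covered by these blocks, and hence lie in $\Lambda$.

Finally, replace $W_Y$ by $w_Y\,\E\mathcal Z_{D(Y)}$ in \eqref{Z}. For an outer set, the sets $D(Y)$ are separated by coasts from one another and from the remaining sea. So the variables $\mathcal Z_{D(Y)}$ are independent of one another and of the other factors, and they can be moved inside the expectation. Iterating gives \eqref{gas}, since the previous paragraphs show that the only remaining constraint is the absence of clashes. \qed

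\section{The weight of a family}\label{sec:weight}

Let $|Y|$ be the number of defects of a type $Y$, and put
\[
a(Y)=\e^{5/3}\big(|Y|+nL\cdot\#\{\text{blocks of the collar}\}\big).
\]

\begin{proposition}\label{key}
There are numbers $\bar U_Y\ge\sup U_Y$ with the following property. For each fixed power $\PP$ of $\beta$, if $\beta$ is large, then for every vertex $p$
\begin{equation}\label{keyeq}
\sum_{Y\ni p}\bar U_Y\,r(Y)^5e^{\PP a(Y)}\le\e^{7/4}.
\end{equation}
The sum is over types with any base layer, and the bounds hold also for the weights of $\mu_\Lambda$. Moreover, for some absolute exponent in $\PP$,
\begin{equation}\label{area}
nL\,\Big|\sum_j|V_j(Y)|-|D(Y)|\Big|\le\PP|Y|.
\end{equation}
\end{proposition}

The proof uses two lemmas. The first shows that rim blocks and stray fronts force a loss of free energy. The second measures that loss.

A non-constant sandwiched section is incident to exactly $n$ faces, and we say that it \emph{owns} them. No face has two owners. A face is \emph{wasted} if it has no endpoint in a good block and is not owned by a section with $\rho<1/5$. A block is \emph{wasteful} if it is incident to at least $nw/4$ wasted faces.

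Tile each layer by \emph{squares}, each consisting of $w/n$ consecutive bands during one window. A square of layer $k$ is \emph{crowded} if at least $w/(100n)$ inversions or bursts of the layers $k-2,\dots,k+2$ meet the columns of the concentric square that is $20$ times larger. Each inversion or burst is counted for at most $C$ squares.

Bursts, wasteful blocks and crowded squares are called \emph{heavy pieces}. A block is \emph{heavy} if it contains a burst, is wasteful, or meets a crowded square of its layer.

\begin{lemma}\label{heavy}
Every rim block is heavy. Every stray front has an endpoint in a heavy block.
\end{lemma}

The \emph{core} of $\omega_Y$ is the list of the trajectories of its non-calm blocks. Let $m'$ be the number of calm blocks followed in their band by a non-calm block. Let $N$ be the number of faces with no endpoint in a calm block, and let $N^*$ be the number of wasted faces. Calm sections are never constant and never meet a frozen spot. Therefore $N$, $N^*$, the stray fronts and the freeness of the kinks in the core do not depend on the calm trajectories.

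\begin{lemma}\label{transfer}
Fix the set of calm blocks, a set $M$ of $b$-edges outside them, and a set $\mathcal B$ of bursts. Sum over the cores that have the bursts $\mathcal B$ and the kinks $M$, and whose other kinks are free. Then
\[
\sum2^{-nm'}\e^{\#\mathrm{kinks}}(1+\e)^{-N}e^{c\e N^*-e^{-cn}N}
\le(1+e^{-cn})^{m'}(C\beta\e)^{|M|}e^{-n|\mathcal B|/200}.
\]
\end{lemma}

\subsection{Proof of Lemma \ref{heavy}}
Let $B$ be a block of layer $k$ that is not good and has no burst. Then $\rho$ varies by less than $1/50$ within each window of $B$.

\emph{Case 1: some section of $B$ has $\rho\le5/8$.} Some other section has $\rho>1/4$, so there is a window $J$ in which $1/5<\rho<2/3$ throughout. During $J$, the block has lines of both signs without kinks.

Consider the bands of the layers $k\pm1$ that cross $B$ entirely during $J$. Call such a band \emph{wrong} if one of its sections in $J$ has at least $n/8$ plus spins, for layer $k+1$, or at least $n/8$ minus spins, for layer $k-1$. A wrong band has a burst in $J$, or produces an inversion where it crosses $B$.

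If the square containing this part of $B$ is not crowded, there are fewer than $w/(100n)$ wrong bands. Each overlaps $B$ in at most $2n$ slices. So in at least $w/2$ slices, the sections adjacent to $B$ belong to bands that are not wrong. In each such slice, at least $n/2$ vertices of $B$ have $+$ below and $-$ above, and hence are incident to a face. These faces are wasted, because the adjacent sections have $\rho>3/4$. Thus $B$ is wasteful.

This covers the case of a good neighbour in the same band, since it shares a section with $B$.

\emph{Case 2: all sections of $B$ have $\rho>5/8$, and $B$ has a good neighbour in an adjacent band.} By symmetry, the sections of $B$ have more than $13n/16$ plus spins. Fix a window of $B$. A wrong band of layer $k+1$ has a burst, or produces an inversion with the good neighbour. As before, if the square is not crowded, at least $w/2$ slices have at least $n/2$ wasted faces just above $B$. This completes the proof for rim blocks.

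\emph{Stray fronts.} Let $B$ and $B'$ contain the lower and upper endpoints, in the slice $y$ and the window $J$. Suppose neither is heavy. By Case~1, all sections of $B$ have more than $13n/16$ plus spins, and all sections of $B'$ have more than $13n/16$ minus spins.

Since $B$ is not wasteful, in more than $w/2$ slices of $J$ it is overlapped by a section of layer $k+1$ with at least $n/8$ plus spins. These sections belong to at least $w/(4n)$ bands. In the same way, at least $w/(4n)$ bands of layer $k$ overlap $B'$ during $J$ in a section with at least $n/8$ minus spins.

The square is not crowded. So at least $w/(5n)$ bands of each collection have no burst in the five windows centred at $J$. Each of these has a line that keeps the indicated sign during those five windows. A band meeting $B$ in the slice $y_1$ crosses a band meeting $B'$ in the slice $y_2$ within $O(n)$ steps of $y_1+y_2-y$. We obtain $(w/5n)^2$ inversions, so the square is crowded, a contradiction. \qed

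\subsection{Proof of Lemma \ref{transfer}}
Let $u$ be the function on sections defined in the Appendix, and let $u_*$ be its value on constant sections. We sum over the core one slice at a time, using the potential $\prod u(s)/u_*$, where the product is over the non-calm sections of the current slice. The potential equals one when $|y|$ is large.

Consider one step, and first ignore $M$ and $\mathcal B$. Let $N_y$ be the contribution of the slice to $N$. By \eqref{u1}, a non-constant sandwiched section multiplies the weighted potential by at most
\[
(1+\e)^n\exp\big(\e e^{-cn}-c\e n1_{\{\rho\ge1/5\}}\big).
\]
It owns $n$ of the $N_y$ faces.

Any other section that can have a free kink is constant and sandwiched, or is near a frozen spot. By \eqref{u2}, it contributes at most $e^{2\e n/\beta}$. It lies within $Cn$ columns and two layers of at least $n$ faces between constant sections, and those faces have no owner. So if $N_y'$ of the $N_y$ faces have no owner, all these sections together contribute at most $e^{C\e N'_y/\beta}$. The remaining sections do not change.

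Every wasted face has no owner, or has an owner with $\rho\ge1/5$. Hence the step multiplies the weighted potential by at most
\[
(1+\e)^{N_y}\exp\big(e^{-cn}N_y-c\e N_y^*\big),
\]
where $N^*_y$ counts the faces of these two kinds among the $N_y$ faces. This number depends only on the current slice, and $\sum_yN_y^*\ge N^*$.

A prescribed kink has weight $\e$ and changes $u$ by a factor of at most $2\beta$. This accounts for $M$.

For each burst in $\mathcal B$, insert the factor $\exp(\#\text{kinks in it}-n/100)\ge1$. By \eqref{u3}, this costs at most $e^{5\e n}$ in each of its $w$ steps, and a factor $e$ for each kink of $M$ in it. The net factor is at most $e^{-n/200}$.

Finally, when a band passes from a calm block to a non-calm block, we sum over its section with the weight $2^{-n}$. By \eqref{u3}, this contributes at most $(1+e^{-cn})/u_*$. When it passes back to a calm block, we remove its factor $u/u_*\ge1/u_*$, at a cost of at most $u_*$. Each kind of passage occurs $m'$ times, so the factors $u_*$ cancel. \qed

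\subsection{Proof of Proposition \ref{key}}
\emph{Step 1: reduction to the core.} In $\omega_Y$, let $F'$ be the number of non-calm blocks of the base layer, and let $V'$ be the number of calm blocks in the other layers. By Lemma~\ref{flat}, each calm vertex at distance more than $20R$ from the marks is incident to exactly one face, whose other endpoint is not calm. Summing \eqref{column} over the columns gives
\begin{equation}\label{faces}
\big|N-nL(F'-V')\big|\le\PP\cdot\#\text{marks}.
\end{equation}
Lemma~\ref{near} gives $N\le\PP|Y|$. The vertices of coast blocks are defects, so \eqref{area} follows.

In \eqref{U}, bound the factors $f$ by $(C\e)^{|K|}$. The sum over collections of decorations with a given union $E$ is at most $(C\e)^{|E|}$.

Next, sum over the calm blocks that are not sea blocks. With given ends, each has weight at most $2^{-n}(1+\e)^{nL}(1+e^{-cn})$. These blocks form $m(Y)+m'$ maximal runs. After summing over its inner sections, each run leaves one factor $2^{-n}$. Using \eqref{faces}, we get $U_Y\le\bar U_Y$, where
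\[
\bar U_Y=e^{a(Y)}C^{\#\text{marks}}\,\e^{|E|+2\#\text{inversions}}\sum_{\text{cores}}2^{-nm'}\e^{\#\text{kinks}}(1+\e)^{-N}.
\]
The sum is over the cores that occur with the type $Y$ for some calm trajectories.

\emph{Step 2: certificates.} To a type and a core we associate the following data, called a \emph{certificate}:
\begin{enumerate}
\item the marks, grouped into \emph{clumps}, which are their components for steps of length at most $R$;
\item for each rim block and each stray front, a heavy piece provided by Lemma~\ref{heavy}, together with all bursts counted for the chosen crowded squares;
\item the list of rim blocks, their good neighbours, and the base layer.
\end{enumerate}
The certificate determines the good blocks. Together with the core, it determines the type.

Clumps and heavy pieces are both called \emph{pieces}. The \emph{body} $S$ of a clump is its vertex set. For a heavy piece, take the blocks of its layer whose indices $i,j$ differ by at most $2$ and $R^2$ from those of a block meeting it. Its body $S$ is the $1$-neighbourhood of their union. The bodies cover $Y$.

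Put $b=\e^{5/3}L|S|$ for a clump, and $b=\e^{5/3}|S|$ for a heavy piece. Then $a(Y)\le\PP\sum b$. Moreover, $b\le\PP\e^{2/3}$ per mark, burst or wasteful block, and $b\le\PP\e^{-1/3}$ for a square.

Sum Step~1 over the types and cores with a given certificate, using Lemma~\ref{transfer}. Each wasteful block gains a factor $e^{-cn}$, because $\e w\ge c$ and a face is incident to only two blocks. Set aside $\e^{1/10}$ from each inversion and $e^{-n/400}$ from each burst. These factors give $e^{-c\beta w/n}$ for each chosen crowded square.

The data in (3) cost a constant for each block meeting a heavy piece, and a factor $Cr(Y)$ for the base layer. A square meets $w/n$ blocks, so its cost is absorbed. Apart from the factors $Cr(Y)e^{\PP\sum b}$, we are left with a product of the weights
\[
q=\begin{cases}
\PP^m\e^{m+0.9i}&\text{for a clump with $m$ marks, $i$ of them inversions},\\
e^{-cn}&\text{for a burst or a wasteful block},\\
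e^{-c\beta w/n}&\text{for a crowded square}.
\end{cases}
\]

At most $\PP^m$ clumps with $m$ marks contain a given vertex. By Lemma~\ref{pair}, a clump with one mark is an inversion. A heavy body has radius at most $\PP L$. Therefore, for every fixed $C$ and $\PP$, and every vertex $p$,
\begin{equation}\label{piece}
\sum_{\text{pieces with }p\in S}q\,r(S)^Ce^{\PP b}\le\e^{1.8}.
\end{equation}

\emph{Step 3: a spanning tree.} Run the merging procedure of Section~\ref{sec:fam} starting from the bodies $S_i$, with radii $r_i$. It ends with one class. Indeed, $Y$ is a single family and clashing is monotone, and the additional bursts clash with their squares.

For a class, let $T$ be the sum of its $r_i$, and put $\alpha=A+1$. Merging radii $r\le r'$ gives a radius of at most $r'+\alpha r$. By induction, each class has radius at most $T^\alpha$. At each merger, join two nearest bodies of the two classes by an edge. Its length is at most $A\min\{T,T'\}^\alpha$.

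Since $T,T'\ge4$, we have $\min\{T,T'\}(T+T')^2\le T^2T'^2$. Another induction gives
\[
\prod_{\text{mergers}}\min\{T,T'\}\le\Big(\sum r_i\Big)^{-2}\prod r_i^2 .
\]
Thus the pieces carry a spanning tree with
\[
r(Y)\prod_{\text{edges }ij}\big(1+d(S_i,S_j)\big)\le\prod_i r_i^C .
\]

The left side of \eqref{keyeq} is therefore bounded by a sum over trees of pieces, rooted at a body that contains $p$. The vertex weights are $q\,r(S)^Ce^{\PP b}$ and the edge weights are $(1+d)^{-5}$. Since $\sum_{p'}(1+d(p,p'))^{-5}\le C$, inequality \eqref{piece} shows that the left side of \eqref{tree} is at most $C|S|\e^{1.8}\le b$. The tree bound and \eqref{piece} now give \eqref{keyeq}. \qed

\section{Rigidity of the interface}\label{sec:end}

The next statement says that the interior of a family has the same free energy, up to a boundary term, in whichever layers it lies. It replaces the shift used in the Euclidean proof.

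\begin{proposition}\label{stable}
There is a fixed power $\PP$ of $\beta$ such that, for large $\beta$ and every type $Y$,
\[
w_Y\le\bar w_Y:=\bar U_Ye^{\PP a(Y)}.
\]
\end{proposition}

\subsection{Polymers}
In \eqref{gas}, write $\chi_B=1+(\chi_B-1)$ and expand. Each term is indexed by a set of \emph{elements}, which are types and blocks. The collar of a block $B$ is $B$ itself, and we put $a(B)=\e^{5/3}nL$.

Split the elements into components, joining two when their collars meet or contain neighbouring blocks. These components are the \emph{polymers}. The expectation factorizes over them. Two elements are \emph{linked} if they are joined in this way or are clashing types. Two polymers are incompatible if they contain linked elements. Thus $Z(V)$ is a polymer partition function.

Suppose the bound of Proposition~\ref{stable} holds for the types in a polymer $P$. Apply Cauchy--Schwarz to the blocks with even and odd index $i$, and use \eqref{chi}. We get
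\[
|w(P)|\le\prod_{x\in P}\bar w_x,\qquad\text{where }\bar w_B=e^{-cn}.
\]

Say that a type $Y$ \emph{reaches} a vertex $p$ if $d(p,Y)\le Ar(Y)$. Summing \eqref{keyeq} over a nearest defect of $Y$, we obtain
\begin{equation}\label{reach}
\sum_{Y\text{ reaching }p}\bar w_Ye^{2a(Y)}\le C\e^{7/4},
\end{equation}
where all base layers are included. If the collar of $Y$ contains a given block, then $Y$ has a defect in a specified set of at most $\PP L$ vertices. Together with \eqref{keyeq} and \eqref{reach}, this gives, for every element $x$,
\[
\sum_{x'\text{ linked to }x}\bar w_{x'}e^{2a(x')}\le a(x).
\]
Put $a(P)=\sum_{x\in P}a(x)$. The tree bound yields
\begin{equation}\label{poly}
\sum_{P\ni x}|w(P)|e^{a(P)}\le\bar w_xe^{2a(x)},
\end{equation}
and hence the Koteck\'y--Preiss condition \eqref{KP} holds.

\subsection{Proof of Proposition \ref{stable}}
We argue by induction on the radius. Let $X$ be a type, and suppose the bound holds for all smaller radii. In each layer, consider the polymers formed by all blocks and all bulk types of radius less than $r(X)$. Their cluster expansion converges, by the previous subsection.

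Distribute the weight of each cluster equally among the blocks of its collars, and let $g$ be the total received by a block. By invariance, $g$ is the same for all blocks of \emph{all} layers. Also $|g|\le\e^{5/3}nL$.

Call an element \emph{exceptional} if it is a coast block of $X$, or a type that reaches a defect of $X$. The collar and the anchors of any other element lie entirely in sea blocks or entirely in land blocks of $\omega_X$. Two linked non-exceptional elements lie in blocks of the same kind. For neighbouring collars this is clear, and for a clash it follows from Lemma~\ref{sep}.

Let $V$ be $V_j(X)$ or $D(X)$. The elements occurring in $Z(V)$ are exactly the non-exceptional ones located in $V$. So a cluster with no exceptional element contributes equally to $\log Z(V)$ and to $g|V|$.

By \eqref{reach}, \eqref{poly} and the cluster estimate in the Appendix, the clusters containing an exceptional element have total absolute weight at most $C\e^{7/4}|X|$, summed over all layers. Hence
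\[
\Big|\log\frac{\prod_jZ(V_j(X))}{Z(D(X))}-g\Big(\sum_j|V_j(X)|-|D(X)|\Big)\Big|\le a(X).
\]
By \eqref{area}, the term containing $g$ is at most $\PP a(X)$ in absolute value. The exponent in $\PP$ is absolute and does not depend on the induction. Since $W_X\le\bar U_X\prod_jZ(V_j(X))$, the bound for $w_X$ follows. The argument applies equally when $X$ has the weight coming from $\mu_\Lambda$. \qed

\subsection{Proof of Theorem \ref{main}}
Formula \eqref{gas} with $V=\Lambda'$ defines a probability measure on sets of types. By Proposition~\ref{rep}, its outermost types have the law of the outermost families of $\omega$.

The probability that a type $Y$ is present is a sum over the polymers $P\ni Y$. Each term is $w(P)$ times the ratio of the partition function of the polymers compatible with $P$ to $Z(\Lambda')$. This ratio has modulus at most $e^{a(P)}$. By \eqref{poly} and \eqref{reach}, a given vertex $p$ is reached by an outermost family with probability at most $C\e^{7/4}$, uniformly in $p$ and $\Lambda$.

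If $p$ is not reached, then $\omega$ is $0$-flat at $p$. If in addition $p$ lies in layer $0$, its block is good.

Given the interface, each bubble is present with probability at most its weight. So a given vertex is enclosed by a bubble with probability at most $C\e^4$. Consequently, (1) and (2) fail under $\mu_\Lambda$ with probability at most $C\e^{7/4}+Cn\e^4\le e^{-2\beta}$. Both events are local, so the bounds pass to any limit point $\mu$.

By (1), $\mu$ is not invariant under left translation by any positive power of $a$. In particular, it is not a mixture of the plus and minus states. If there were finitely many extremal states, some positive power of $a$ would fix each of them, and hence would fix $\mu$. \qed

\appendix
\section{Auxiliary inequalities}

\subsection*{Trees}
Let $q(x)\ge0$ be vertex weights and $K(x,x')\ge0$ edge weights. Suppose that
\begin{equation}\label{tree}
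\sum_{x'}K(x,x')q(x')e^{b(x')}\le b(x)\qquad\text{for all }x.
\end{equation}
Then the trees of distinct objects rooted at $x$ have total weight at most $q(x)e^{b(x)}$. This follows by induction on the depth.

\subsection*{Cluster expansion}
We use the following theorem; see \cite{KP} and \cite[Chapter 5]{FV}. Suppose that polymers have real weights $w(P)$, that each is incompatible with itself, and that
\begin{equation}\label{KP}
\sum_{P'\text{ incompatible with }P}|w(P')|e^{a(P')}\le a(P).
\end{equation}
Then the logarithm of the partition function of any set of polymers with $\sum|w|e^a<\infty$ is the absolutely convergent sum of the weights of its clusters. Clusters are collections that are connected by incompatibility, and their weights do not depend on the ambient set. The clusters containing $P$ have total absolute weight at most $|w(P)|e^{a(P)}$. Removing the polymers incompatible with $P$ changes the logarithm by at most $a(P)$.

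For the bubbles in Section~\ref{sec:int}, the condition holds with $a$ equal to the number of edges, even after multiplying the weight of each edge by $ce^{2\beta}$. Grouping clusters by their union gives the stated bound on $\Phi_\Lambda$.

\subsection*{One band}
Let $\lambda=1/20$ and
\[
u_0(s)=1+e^{\lambda(\Sigma(s)-n/8)}+e^{\lambda(-\Sigma(s)-n/8)}.
\]
Put $u=\beta u_0$ on the two constant sections, and $u=u_0$ on all the others. Let $T_\e h(s)=\sum_{s'}\e^{\#\{i:s_i\ne s'_i\}}h(s')$. For non-constant $s$,
\begin{equation}\label{u1}
T_\e u(s)\le(1+\e)^nu(s)\exp\big(\e e^{-cn}-c\e n1_{\{\rho(s)\ge1/5\}}\big).
\end{equation}
Indeed, $T_\e1=(1+\e)^n$, and multiplying the contributions of the $n$ lines gives
\[
T_\e e^{\lambda\Sigma}\le(1+\e)^ne^{\lambda\Sigma}\exp\Big(\frac{\e\sinh2\lambda}{1+\e}\,(n\tanh\lambda-\Sigma)\Big).
\]
The last exponent is positive only if $\Sigma<n/20$, and there the corresponding term of $u_0$ is at most $e^{-cn}$. If $\Sigma\ge n/5$, that term dominates $u_0$ and the exponent is at most $-c\e n$. The other exponential term is symmetric.

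One flip changes $u_0$ by a factor of at most $e^{0.1}$. So the extra factor $\beta$ at the constant sections adds at most $C\beta\e\,u(s)$. This is absorbed when $\rho\ge1/5$, because $n\ge\beta^2$. When $\rho<1/5$, at least $2n/5$ flips are needed to reach a constant section, and the addition is negligible. This proves \eqref{u1}.

If $s$ is constant and $s'$ differs from it by one flip, then
\begin{equation}\label{u2}
T_\e u(s)\le e^{2\e n/\beta}u(s),\qquad u(s')+\e u(s)\le e^{2\e n/\beta}u(s'),
\end{equation}
because $u_0$ is largest at the constant sections. Finally,
\begin{equation}\label{u3}
T_{e\e}u\le e^{4\e n}u,\qquad 2^{-n}\sum_su(s)\le1+e^{-cn}.
\end{equation}
The first inequality follows from $e^{1.1}<3.1$, and the second from $\cosh\lambda\le e^{\lambda^2/2}$.

\end{document}
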